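\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\pO}{\partial\Omega}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Tt}{T_{\mathrm{tan}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{\bf The maximum modulus estimate and the $L^p$ Dirichlet problem for the nonstationary Stokes system in Lipschitz cylinders over $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
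\maketitle

\noindent{\bf Abstract:} We prove the maximum modulus estimate for the nonstationary Stokes system, with bounded tangential boundary velocity and zero initial velocity, in every bounded Lipschitz domain in $\R^3$ with connected boundary. More generally, we solve the Dirichlet problem with tangential data in $L^p$, with non-tangential maximal function estimates, for $2-\varepsilon<p\le\infty$. For data with a normal component and $2-\varepsilon<p<\infty$, we show that the problem is solvable in $L^p$ if and only if the $L^p$ Neumann problem for the Laplacian is solvable in the same domain.

\tableofcontents

\section{Introduction}

Let $\Om\subset\R^3$ be a bounded Lipschitz domain with connected boundary. Denote by $n$ its outer unit normal and by $\sigma$ the surface measure, and put $\delta(x):=\dist(x,\pO)$ and $S:=\pO\times(0,\infty)$. We consider the problem
\begin{equation}\label{IBVP}
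\left\{\begin{aligned}
\partial_tu-\Delta u+\nabla\pi=0,\quad \dv u&=0 &&\text{in }\Om\times(0,\infty),\\
u&=g&&\text{on }S,\\
u(\cdot,0)&=0&&\text{in }\Om .
\end{aligned}\right.
\end{equation}
The datum $g$ is called \emph{admissible} if $\int_{\pO}g(\cdot,t)\cdot n\,d\sigma=0$ for a.e.\ $t$. It is called \emph{tangential} if $g\cdot n=0$ a.e. Tangential data describe impermeable walls which slide along themselves, as in the lid-driven cavity.

Fix a sufficiently large aperture $a>2$, and for $\xi\in\pO$ set
\[
\Gamma(\xi):=\{x\in\Om:|x-\xi|<a\delta(x)\},\qquad N(u)(\xi,t):=\sup_{x\in\Gamma(\xi)}|u(x,t)|.
\]
The same notation is used for functions of $x$ alone. By an \emph{$L^p$ solution} of \eqref{IBVP} we mean a measurable vector field $u$ with the following properties.
\begin{itemize}
\item For a.e.\ $t$, the field $u(\cdot,t)$ is continuous and divergence free, and $N(u)\in L^p(S)$.
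\item For a.e.\ $(\xi,t)\in S$, we have $u(x,t)\to g(\xi,t)$ as $x\to\xi$ in $\Gamma(\xi)$.
\item For each divergence free $\psi\in C_0^\infty(\Om)^3$,
\begin{equation}\label{weak}
\int_\Om u(x,t)\cdot\psi(x)\,dx=\int_0^t\!\!\int_\Om u(x,\tau)\cdot\Delta\psi(x)\,dx\,d\tau\qquad\text{for a.e. }t>0 .
\end{equation}
\end{itemize}
The pressure is then recovered as a distribution by de Rham's theorem.

Our main results are the following two theorems. The first contains the maximum modulus estimate, also known as the Agmon--Miranda maximum principle.

\begin{theorem}\label{thm1}
There is $\varepsilon=\varepsilon(\Om)>0$ with the following property. If $2-\varepsilon<p\le\infty$ and $g\in L^p(S)$ is tangential, then \eqref{IBVP} has a unique $L^p$ solution, and
\begin{equation}\label{mainLp}
\|N(u)\|_{L^p(S)}\le C\|g\|_{L^p(S)},
\end{equation}
where $C$ depends only on $\Om$, $a$ and $p$. In particular,
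\begin{equation}\label{mainMax}
\|u\|_{L^\infty(\Om\times(0,\infty))}\le C\|g\|_{L^\infty(S)} .
\end{equation}
\end{theorem}

We say that $(N)_p$ holds in $\Om$ if, for each $h\in L^p(\pO)$ of mean zero, there is a harmonic function $\phi$ with $n\cdot\nabla\phi=h$ non-tangentially and $\|N(\nabla\phi)\|_p\le C\|h\|_p$.

\begin{theorem}\label{thm2}
Let $\varepsilon$ be as in Theorem \ref{thm1}, and let $2-\varepsilon<p<\infty$. The following are equivalent.
\begin{enumerate}
\item[(i)] For every admissible $g\in L^p(S)$, problem \eqref{IBVP} has an $L^p$ solution satisfying \eqref{mainLp}, with $C$ independent of $g$.
\item[(ii)] $(N)_p$ holds in $\Om$.
\end{enumerate}
The solution in \emph{(i)} is unique.
\end{theorem}

By the known theory of the Neumann problem, (i) therefore holds for $p$ near $2$ in every $\Om$ \cite{DK1}. It holds for all $2-\varepsilon<p<\infty$ when $\Om$ is $C^1$ \cite{FJR} or convex \cite{GS1}. For each $p>2$ it fails in some Lipschitz domain (see \cite{K}).

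The $L^2$ theory of \eqref{IBVP} in Lipschitz cylinders is due to Shen \cite{S1}, and it was extended to time-varying domains by Hofmann and Nystr\"om \cite{HN}. In three space dimensions, the full $L^p$ theory was obtained by Dahlberg and Kenig \cite{DK2} for the Lam\'e system, by Brown and Shen \cite{BS1} for parabolic systems, and by Shen \cite{S2} for the stationary Stokes system. For the nonstationary Stokes system, maximum modulus estimates were proved by Solonnikov \cite{So} under smoothness assumptions on the domain, and by Chang and Choe \cite{CC} in $C^2$ domains, using hydrodynamic potentials. To our knowledge, \eqref{mainMax} has remained open in Lipschitz domains, and so has the determination of the range $p>2$ in \eqref{mainLp}. A related question is the $L^\infty$ theory with \emph{zero} boundary data and nonzero initial data. It was treated by Abe and Giga \cite{AG} in smooth domains, and by Geng and Shen \cite{GS2} in $C^1$ domains and planar Lipschitz domains. We do not address that question. As in those two papers, the Neumann problem for the Laplacian is what controls the effect of the pressure.

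The usual route to an Agmon--Miranda estimate is to split the datum over dyadic annuli, and to sum the pieces by combining $L^2$ solvability with H\"older decay at the boundary. This scheme goes back to \cite{DK2}; see also \cite{S2}, and \cite[Section 4]{HZ} for the form used in Lemma \ref{lem:stat} below. For \eqref{IBVP} the required decay is not available. At time frequency $\lambda$, and at distances much larger than $r=|\lambda|^{-1/2}$, the velocity behaves like the \emph{gradient} of a H\"older continuous function, and it may grow towards the boundary. On an annulus of radius $R$ this costs a factor $R/r$. We show that exactly this factor is recovered for tangential data. Such data pair only with the wall shear of the dual solution, and the shear is determined by a boundary layer of thickness $r$. The large-scale estimate is proved by approximation and iteration, a method from homogenization theory \cite{AL,AS,S4}. The layer is controlled by the uniform $L^2$ estimate of Shen \cite{S3}.

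\begin{remark}
For bounded admissible data that are not tangential, let $\phi(\cdot,t)$ solve the Neumann problem with datum $g(\cdot,t)\cdot n$. If $\nabla\phi$ is bounded, then Theorem \ref{thm1}, applied to $g-\nabla\phi|_S$, gives a solution with $\|u\|_\infty\le C(\|g\|_\infty+\|\nabla\phi\|_\infty)$. The second term cannot simply be dropped, even in a ball; see Remark \ref{rem:infty}.
\end{remark}

Section 2 contains the known results that we use, and their local consequences. In Section 3 we study the Stokes resolvent at scales larger than $|\lambda|^{-1/2}$. In Section 4 we deduce pointwise bounds for its Poisson operator. Theorems \ref{thm1} and \ref{thm2} are proved in Sections 5 and 6.

\section{Preliminaries}

We write $A\lesssim B$ if $A\le CB$, with $C$ depending only on $\Om$, $a$ and the exponents. In particular, $C$ never depends on $\lambda$. Vector fields are complex valued, and the dot product is bilinear. For $\zeta\in\pO$ put
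\[
\Om(\zeta,R):=\Om\cap B(\zeta,R),\qquad \Delta(\zeta,R):=\pO\cap B(\zeta,R).
\]
We use two standard consequences of the definition of $N$, valid in any bounded Lipschitz domain $D\subset\R^3$:
\begin{equation}\label{solid}
\|u\|_{L^{3p/2}(D)}\lesssim\|N(u)\|_{L^p(\partial D)},\qquad
\int_{\{x\in D:\,\dist(x,\partial D)<t\}}|u|^2\lesssim t\int_{\partial D}N(u)^2\,d\sigma .
\end{equation}

There are $M,R_0>0$ such that, for each $\zeta\in\pO$, after a rigid motion taking $\zeta$ to $0$,
\[
D_R=D(\zeta,R):=\Om\cap\{|x'|<R,\ |x_3|<LR\}=\{|x'|<R,\ \varphi(x')<x_3<LR\},\qquad 0<R\le4R_0 .
\]
Here $L:=10(1+M)$ and $\|\nabla\varphi\|_\infty\le M$. We call $D_R$ a box, and $\pO\cap\partial D_R$ its bottom. We have $\Om(\zeta,R)\subset D_R\subset\Om(\zeta,2LR)$. Set $\kappa:=8L$.

Each box is star-shaped with respect to a ball of radius comparable to $R$. Hence, if $h\in H^1_0(D_R)$ has mean zero, Bogovski\u\i's operator \cite[Section III.3]{G} provides $z\in H^2_0(D_R)^3$ with
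\begin{equation}\label{bog}
\dv z=h,\qquad \|\nabla z\|_2\lesssim\|h\|_2,\qquad\|\nabla^2z\|_2\lesssim\|\nabla h\|_2 .
\end{equation}
Next, suppose that $\phi\in H^1(D_R)$ is harmonic and has zero Neumann data on the bottom, in the weak sense. Flattening the bottom, reflecting, and using the De Giorgi--Nash theorem with Caccioppoli's inequality, we obtain $\alpha_0=\alpha_0(M)>0$ such that
\begin{equation}\label{DGN}
\|\nabla\phi\|_{L^2(D_\rho)}\lesssim(\rho/R)^{\frac12+\alpha_0}\|\nabla\phi\|_{L^2(D_R)},\qquad0<\rho\le R.
\end{equation}

Let $\Sigma:=\{\lambda\ne0:|\arg\lambda|<3\pi/4\}$. For $\lambda\in\Sigma\cup\{0\}$ we consider the system
\begin{equation}\label{res}
\lambda v-\Delta v+\nabla\pi=f,\qquad\dv v=0 .
\end{equation}
For $f\in L^2(\Om)^3$, let $\cR_\lambda f\in H^1_0(\Om)^3$ be its variational solution. The associated pressure lies in $L^2(\Om)$. The operator $\cR_\lambda$ is holomorphic in $\lambda\in\Sigma$, and
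\begin{equation}\label{energy}
|\lambda|\,\|\cR_\lambda f\|_2\lesssim\|f\|_2,\qquad\int_\Om\cR_\lambda f\cdot h=\int_\Om f\cdot\cR_\lambda h .
\end{equation}
Let $L^p_n$ be the space of $g\in L^p(\pO)^3$ with $\int g\cdot n\,d\sigma=0$, and let $L^p_{\tan}$ be its subspace of tangential fields.

\begin{theorem}[\cite{FKV,MW} for (a), \cite{BS2} for (b)]\label{thmA}\leavevmode
\begin{enumerate}
\item[(a)] Let $p$ be sufficiently close to $2$, and let $g\in L^p_n$. There is a unique solution $\cP_0g$ of \eqref{res}, with $\lambda=0$ and $f=0$, such that $N(\cP_0g)\in L^p(\pO)$ and $\cP_0g\to g$ non-tangentially a.e. It satisfies $\|N(\cP_0g)\|_p\lesssim\|g\|_p$. If $g$ is Lipschitz, then $\cP_0g\in H^1(\Om)^3$, with trace $g$.
\item[(b)] There is $\ell\in(3,6)$ such that $\|\nabla\cR_0f\|_{L^\ell(\Om)}\lesssim\|f\|_{W^{-1,\ell}(\Om)}$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Section 5]{S3}}; \cite{FKV} for $\lambda=0$]\label{thmB}
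Let $D\subset\R^3$ be a bounded Lipschitz domain with connected boundary, and let $\lambda\in\Sigma\cup\{0\}$. If $v$ solves \eqref{res} with $f=0$ in a neighborhood of $\overline D$, then
\[
\|N(v)\|_{L^2(\partial D)}\le C\|v\|_{L^2(\partial D)} .
\]
Here $N$ is taken relative to $D$. The constant depends only on the aperture and the Lipschitz character of $D$, and not on $\lambda$ or $\diam D$.
\end{theorem}

We now fix the exponents. Let $\alpha:=\min(\alpha_0/2,\,1-3/\ell)\in(0,1/2)$. Choose $p_0\in(4/3,2)$ so close to $2$ that Theorem \ref{thmA}(a) holds for $p=p_0$, and that
\begin{equation}\label{eta}
\eta:=\frac2{p_0}-1<\alpha .
\end{equation}
Let $s>2$ be the exponent conjugate to $p_0$. We shall prove the theorems with $\varepsilon:=2-p_0$.

By Theorem \ref{thmA}, \eqref{solid}, and the inequalities of H\"older, Sobolev and Morrey, for $0<R\lesssim1$ we have
\begin{align}
\|\cP_0g\|_{L^2(\Om(\zeta,R))}&\lesssim R^{\frac12-\eta}\|g\|_{p_0},&&g\in L^{p_0}_n,\label{P0loc}\\
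|\cR_0F(x)|&\lesssim(\delta(x)/R)^{\alpha}R^{\frac12}\|F\|_2,&&x\in\Om(\zeta,R),\quad F=0\text{ outside }\Om(\zeta,R).\label{R0loc}
\end{align}
For \eqref{R0loc}, note that $L^{\ell_*}\subset W^{-1,\ell}$ when $1/\ell_*=1/\ell+1/3$, and that $\|F\|_{\ell_*}\lesssim R^{3/\ell-1/2}\|F\|_2$. In particular, $\cR_0$ maps $L^2(\Om)^3$ to fields that are continuous on $\overline\Om$ and vanish on $\pO$.

\begin{lemma}\label{lem:int}
Let $\lambda\in\Sigma\cup\{0\}$, and let $v$ solve \eqref{res} with $f=0$ in $B(x,2t)$. Then
\[
t^{3/2}|v(x)|+t\,\|\nabla v\|_{L^2(B(x,t))}\lesssim\|v\|_{L^2(B(x,2t))}.
\]
\end{lemma}

\begin{proof}
The center of a ball lies in each of its non-tangential regions. So Theorem \ref{thmB} gives $\tau^2|v(x)|^2\lesssim\int_{\partial B(x,\tau)}|v|^2$ for $t<\tau<2t$, and we integrate in $\tau$.

Let $\chi\in C_0^\infty(B(x,2t))$ be a standard cutoff, equal to $1$ on $B(x,t)$. The vorticity $\omega=\curl v$ satisfies $\lambda\omega-\Delta\omega=0$. Testing with $\chi^4\overline\omega$, and using $|\arg\lambda|<3\pi/4$ when $\lambda\neq0$, we get $\|\chi^2\nabla\omega\|_2\lesssim t^{-1}\|\chi\omega\|_2$. Hence
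\[
\|\chi\omega\|_2^2=\int v\cdot\curl(\chi^2\overline\omega)\lesssim t^{-1}\|\chi\omega\|_2\|v\|_{L^2(B(x,2t))}.
\]
The gradient bound follows from $\|\nabla(\chi v)\|_2^2=\|\curl(\chi v)\|_2^2+\|\dv(\chi v)\|_2^2$.
\end{proof}

We next define the traction. Let $v=\cR_0F$, with pressure $\pi$. The functional
\[
\Lambda(w):=\int_\Om\big(\nabla v:\nabla w-\pi\dv w-F\cdot w\big),\qquad w\in H^1(\Om)^3,
\]
depends only on the trace $h$ of $w$. If $h\in L^{p_0}_n$ is Lipschitz, we may take $w=\cP_0h$, and then $\Lambda=-\int F\cdot\cP_0h$. By \eqref{P0loc} and duality, $\Lambda$ is represented on Lipschitz traces by a field $T\in L^s(\pO)^3$. The annihilator of $L^{p_0}_n$ is spanned by $n$. Therefore the tangential part $\Tt:=T-(T\cdot n)n$, which does not depend on the constant in $\pi$, satisfies
\begin{equation}\label{Tglob}
\|\Tt\|_{L^s(\pO)}\lesssim R^{\frac12-\eta}\|F\|_2\qquad\text{if }F=0\text{ outside }\Om(\zeta,R).
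\end{equation}
The traction of $v=\cR_\lambda f$ is defined by writing $v=\cR_0(f-\lambda v)$.

\begin{lemma}\label{lem:loc}
Let $\zeta\in\pO$ and $0<R\le R_0$. Suppose that $v\in H^1(\Om)^3$ vanishes on $\Delta(\zeta,\kappa R)$, and that $-\Delta v+\nabla\pi=F\in L^2(\Om)^3$ and $\dv v=0$ in $\Om$. Put
\[
\cE:=R^{-3/2}\|v\|_{L^2(\Om(\zeta,\kappa R))}+R^{1/2}\|F\|_{L^2(\Om(\zeta,\kappa R))}.
\]
Then
\begin{equation}\label{locab}
\|\nabla v\|_{L^2(\Om(\zeta,R))}\lesssim R^{1/2}\cE,\qquad|v(x)|\lesssim(\delta(x)/R)^\alpha\cE\quad\text{for }x\in\Om(\zeta,R).
\end{equation}
If $v\in H^1_0(\Om)^3$, then also
\begin{equation}\label{locc}
\|\Tt\|_{L^s(\Delta(\zeta,R))}\lesssim R^{-\eta}\cE .
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi_1$ be a standard cutoff, equal to $1$ on $D_{2R}$ and vanishing near the top and sides of $D_{4R}$. Let $z_1\in H^2_0(D_{4R})^3$ be given by \eqref{bog} with $h=\dv(\chi_1^2\overline v)=2\chi_1\nabla\chi_1\cdot\overline v$. With all norms taken on $D_{4R}$,
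\[
\|z_1\|_2\lesssim\|v\|_2,\qquad\|\nabla^2z_1\|_2\lesssim R^{-1}\|\chi_1\nabla v\|_2+R^{-2}\|v\|_2 .
\]
Test the equation with the divergence free field $\chi_1^2\overline v-z_1$, and use $\int\nabla v:\nabla z_1=-\int v\cdot\Delta z_1$. Young's inequality gives $\|\nabla v\|_{L^2(D_{2R})}\lesssim R^{1/2}\cE$, which contains the first bound in \eqref{locab}. Subtract from $\pi$ its mean on $D_{2R}$. By Ne\v cas' inequality we then have $\|\pi\|_{L^2(D_{2R})}\lesssim R^{1/2}\cE$ as well.

Now let $\chi$ be a standard cutoff, equal to $1$ on $D_R$ and vanishing near the top and sides of $D_{2R}$. Let $z\in H^2_0(D_{2R})^3$ be given by \eqref{bog} with $h=\nabla\chi\cdot v$. Extended by zero, $V:=\chi v-z$ is a divergence free element of $H^1_0(\Om)^3$, and
\[
-\Delta V+\nabla(\chi\pi)=\widetilde F:=\chi F-2(\nabla\chi\cdot\nabla)v-(\Delta\chi)v+\pi\nabla\chi+\Delta z .
\]
The field $\widetilde F$ is supported in $\overline{D_{2R}}$, and $\|\widetilde F\|_2+\|\nabla^2z\|_2\lesssim R^{-1/2}\cE$. We apply \eqref{R0loc} to $V=\cR_0\widetilde F$. Morrey's inequality gives $|z(x)|\lesssim\delta(x)^{1/2}\|\nabla^2z\|_2$. Since $v=V+z$ on $D_R$, the second bound in \eqref{locab} follows.

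Finally, let $v\in H^1_0(\Om)^3$. Integration by parts, using $z\in H^2_0$, shows that the functional $\Lambda$ of $(V,\chi\pi)$ at $w$ equals that of $(v,\pi)$ at $\chi w$. So the traction of $V$ is $\chi T$, and \eqref{locc} follows from \eqref{Tglob}.
\end{proof}

For $\lambda\in\Sigma$ and $g\in L^{p_0}_n$, define the Poisson operator
\begin{equation}\label{defP}
\cP_\lambda g:=\cP_0g-\lambda\cR_\lambda\cP_0g .
\end{equation}
By \eqref{energy} and \eqref{P0loc}, we have $\|\cP_\lambda g\|_{L^2(\Om)}\lesssim\|g\|_{p_0}$. Moreover,
\begin{equation}\label{diff}
\cP_\lambda g-\cP_0g=-\lambda\cR_0\cP_\lambda g .
\end{equation}

\begin{lemma}\label{lem:P}
Let $\lambda\in\Sigma$ and $g\in L^{p_0}_n$.
\begin{enumerate}
\item[(a)] $\cP_\lambda g$ is the unique solution $U$ of \eqref{res}, with $f=0$, such that $N(U)\in L^{p_0}(\pO)$ and $U\to g$ non-tangentially a.e.
\item[(b)] If $g$ is tangential, $f\in L^2(\Om)^3$, and $T$ is the traction of $\cR_\lambda f$, then
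\begin{equation}\label{dual}
\int_\Om\cP_\lambda g\cdot f=-\int_{\pO}\Tt\cdot g\,d\sigma .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{diff} and the continuity of $\cR_0F$ on $\overline\Om$, the field $\cP_\lambda g$ has the stated properties. Conversely, such a $U$ lies in $L^2(\Om)^3$, by \eqref{solid}. Put $w:=-\lambda\cR_0U$. The uniqueness in Theorem \ref{thmA}(a) gives $U-w=\cP_0g$. Thus $w=-\lambda\cR_0(w+\cP_0g)$, that is, $w=-\lambda\cR_\lambda\cP_0g$.

(b) Let $v=\cR_\lambda f$, and first let $g\in L^{p_0}_n$ be Lipschitz, but not necessarily tangential. Then $U=\cP_\lambda g\in H^1(\Om)^3$, and $\int(\nabla v:\nabla U+\lambda v\cdot U)=0$. The definition of $T$ gives $\int T\cdot g\,d\sigma=-\int f\cdot U$. By density, this identity holds for all $g\in L^{p_0}_n$. For tangential $g$ we have $T\cdot g=\Tt\cdot g$.
\end{proof}

\section{The resolvent at large scales}

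Throughout this section, $\lambda\in\Sigma$, $r:=|\lambda|^{-1/2}\le R_0$, and $v=\cR_\lambda f$. If $f$ vanishes on $\Om(\zeta,R)$ with $R>\diam\Om$, then $v=0$. So we may assume that all the radii below are $\lesssim1$.

The first lemma shows that the gradient and the wall shear are controlled by a layer of thickness $r$.

\begin{lemma}\label{lem:layer}
Let $\zeta\in\pO$ and $R\ge r$, and suppose that $f=0$ in $\Om(\zeta,4R)$. Put $A:=\|v\|_{L^2(\Om(\zeta,4R))}$. Then
\begin{align}
\int_{\Om(\zeta,2R)\cap\{\delta<t\}}|v|^2&\lesssim\frac tR\,A^2\qquad\text{for all }t>0,\label{L1}\\
\|\nabla v\|_{L^2(\Om(\zeta,R))}&\lesssim(rR)^{-1/2}A,\label{L2}\\
\|\Tt\|_{L^s(\Delta(\zeta,R))}&\lesssim r^{-1-\eta}R^{-1/2}A .\label{L3}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{L1} we may assume that $t\le cR$, with $c$ small. The domain of integration is then covered by a bounded number of boxes $D_{R'}=D(\zeta',R')$, with $R'\approx R$ and $D_{2R'}\subset\Om(\zeta,4R)$. Fix one of them, and let $1<\tau<3/2$. For small $e>0$, the translate $v(\cdot+(0,0,e))$ solves the homogeneous system in a neighborhood of $\overline{D_{\tau R'}}$. It converges to $v$ in $H^1(D_{\tau R'})$ as $e\to0$. Theorem \ref{thmB} and \eqref{solid} therefore give
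\[
\int_{D_{R'}\cap\{\delta<t\}}|v|^2\lesssim t\int_{\partial D_{\tau R'}}|v|^2\,d\sigma=t\int_{\partial D_{\tau R'}\setminus\pO}|v|^2\,d\sigma .
\]
Integration in $\tau$ yields \eqref{L1}.

Let $r':=r/(4\kappa)$, and let $\{\zeta_j\}$ be a maximal $r'/2$-separated subset of $\Delta(\zeta,3R/2)$. The balls $B(\zeta_j,r')$ cover both $\Delta(\zeta,R)$ and $\Om(\zeta,R)\cap\{\delta<r'/2\}$. The sets $\Om(\zeta_j,\kappa r')$ have bounded overlap, and they lie in $\Om(\zeta,2R)\cap\{\delta<r\}$. Apply Lemma \ref{lem:loc} at $\zeta_j$, with radius $r'$. There the force is $F=-\lambda v$, so the corresponding quantities $\cE_j$ satisfy
\begin{equation}\label{sumE}
\sum_j\cE_j^2\lesssim r^{-3}\int_{\Om(\zeta,2R)\cap\{\delta<r\}}|v|^2\lesssim r^{-2}R^{-1}A^2 .
\end{equation}
Since $s>2$, \eqref{locc} gives
\[
\|\Tt\|_{L^s(\Delta(\zeta,R))}\lesssim r^{-\eta}\Big(\sum_j\cE_j^s\Big)^{1/s}\le r^{-\eta}\Big(\sum_j\cE_j^2\Big)^{1/2},
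\]
which proves \eqref{L3}.

By \eqref{locab} and \eqref{sumE}, the integral of $|\nabla v|^2$ over $\Om(\zeta,R)\cap\{\delta<r'/2\}$ is $\lesssim(rR)^{-1}A^2$. For $r'/2\le t\le R$, cover $\Om(\zeta,R)\cap\{t\le\delta<2t\}$ by balls of radius $t/4$, centered in that set, whose doubles have bounded overlap. By Lemma \ref{lem:int} and \eqref{L1}, the integral of $|\nabla v|^2$ over this set is $\lesssim t^{-2}(t/R)A^2$. Summing over dyadic $t$ gives \eqref{L2}.
\end{proof}

The second lemma shows that, above the scale $r$, the velocity obeys the same Morrey estimate as the gradient of a solution of the Neumann problem.

\begin{lemma}\label{lem:decay}
Let $\xi\in\pO$, and suppose that $f=0$ in $\Om(\xi,R)$. Then, for $r\le\rho\le R$,
\begin{equation}\label{decay}
\|v\|_{L^2(\Om(\xi,\rho))}\lesssim(\rho/R)^{\frac12+\alpha}\|v\|_{L^2(\Om(\xi,R))}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\Phi(\rho):=\|v\|_{L^2(\Om(\xi,\rho))}$. Since $\Phi$ is nondecreasing, we may assume that $R\le R_0$ and that $r\le R':=R/(16L)$. Note that $D_{2R'}\subset\Om(\xi,R/4)$.

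We first show that $v$ is close to a gradient on $D_{R'}$. Let $z\in C_0^\infty(D_{R'})^3$ be divergence free. Take a smooth mollifier $\theta_r=r^{-3}\theta(\cdot/r)$, with $\theta\ge0$ of integral one, supported in $\{|y|<1,\ y_3>M|y'|\}$. Then $z_r:=\theta_r*z$ is divergence free and belongs to $C_0^\infty(D_{2R'})^3$. The equation gives
\[
\Big|\int v\cdot z_r\Big|=r^2\Big|\int\nabla v:\nabla z_r\Big|\lesssim r\|\nabla v\|_{L^2(D_{2R'})}\|z\|_2 .
\]
If $x\in D_{R'}$ and $y\in\operatorname{supp}\theta_r$, the segment from $x$ to $x+y$ lies in $D_{2R'}$. Hence
\[
\Big|\int v\cdot(z-z_r)\Big|=\Big|\iint z(x)\cdot\big(v(x)-v(x+y)\big)\theta_r(y)\,dy\,dx\Big|\lesssim r\|\nabla v\|_{L^2(D_{2R'})}\|z\|_2 .
\]
Let $\nabla\phi$, with $\phi\in H^1(D_{R'})$, be the orthogonal projection of $v$ onto the gradients in $L^2(D_{R'})^3$. The fields $z$ above are dense in the orthogonal complement of the gradients. So the last two estimates, together with \eqref{L2}, give
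\begin{equation}\label{approx}
\|v-\nabla\phi\|_{L^2(D_{R'})}\lesssim r\|\nabla v\|_{L^2(\Om(\xi,R/4))}\lesssim(r/R)^{1/2}\Phi(R).
\end{equation}

If $\psi\in H^1(D_{R'})$ vanishes near the top and sides of $D_{R'}$, then $\int\nabla\phi\cdot\nabla\psi=\int v\cdot\nabla\psi=0$, because $v$ is divergence free and vanishes on the bottom. Thus \eqref{DGN} applies to $\phi$. Also $\|\nabla\phi\|_2\le\Phi(R)$. Combining this with \eqref{approx}, we obtain
\[
\Phi(\vartheta R)\le C_0\big(\vartheta^{\frac12+\alpha_0}+(r/R)^{1/2}\big)\Phi(R),\qquad0<\vartheta\le\frac1{16L}.
\]
Since $\alpha<\alpha_0$, we can fix $\vartheta$ so that $C_0\vartheta^{\alpha_0-\alpha}\le1/2$. We then fix $K_0\ge16L$ so that $C_0K_0^{-1/2}\le\frac12\vartheta^{\frac12+\alpha}$. It follows that $\Phi(\vartheta R)\le\vartheta^{\frac12+\alpha}\Phi(R)$ whenever $R\ge K_0r$. The same argument applies at every smaller radius which is at least $K_0r$. Iteration and the monotonicity of $\Phi$ give \eqref{decay}.
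\end{proof}

\section{Pointwise bounds for the Poisson operator}

For $g\in L^{p_0}_{\tan}$ and $\xi\in\pO$, set
\[
\m_g(\xi):=\sup_{R>0}\Big(R^{-2}\int_{\Delta(\xi,R)}|g|^{p_0}\,d\sigma\Big)^{1/p_0}.
\]
Then
\begin{equation}\label{gball}
\|g\|_{L^{p_0}(\Delta(\xi,R))}\le R^{1+\eta}\m_g(\xi),\qquad\|g\|_{L^{p_0}(\pO)}\lesssim\m_g(\xi).
\end{equation}
The goal of this section is the following estimate. Put $\beta:=\alpha/2$.

\begin{proposition}\label{prop:main}
Let $g\in L^{p_0}_{\tan}$, $\xi\in\pO$ and $x\in\Gamma(\xi)$. Then $|\cP_0g(x)|\lesssim\m_g(\xi)$, and for all $\lambda\in\Sigma$,
\begin{align}
|\cP_\lambda g(x)|&\lesssim\big(|\lambda|\delta(x)^2\big)^{-\beta}\,\m_g(\xi),\label{high}\\
|\cP_\lambda g(x)-\cP_0g(x)|&\lesssim\big(|\lambda|\delta(x)^2\big)^{\beta}\,\m_g(\xi).\label{low}
\end{align}
\end{proposition}

We abbreviate $\m:=\m_g(\xi)$, and begin with the stationary problem.

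\begin{lemma}\label{lem:stat}
For $0<\rho\lesssim1$, we have $\|\cP_0g\|_{L^2(\Om(\xi,\rho))}\lesssim\rho^{3/2}\m$.
\end{lemma}

\begin{proof}
Let $g_0$ be the restriction of $g$ to $\Delta(\xi,2\rho)$. For $k\ge1$, let $g_k$ be its restriction to $\Delta(\xi,2^{k+1}\rho)\setminus\Delta(\xi,2^k\rho)$. Each $g_k$ is tangential, and so lies in $L^{p_0}_n$. Fix $k$ with $g_k\neq0$, and put $R:=2^k\rho$. By \eqref{P0loc} and \eqref{gball},
\[
\|\cP_0g_k\|_{L^2(\Om(\xi,R))}\lesssim R^{3/2}\m .
\]
We claim that
\begin{equation}\label{gk}
\|\cP_0g_k\|_{L^2(\Om(\xi,\rho))}\lesssim2^{-k\alpha}\rho^{3/2}\m .
\end{equation}
Let $R':=\min(R/(2\kappa),R_0)\approx R$. If $\rho>R'$, then $2^k\lesssim1$, and \eqref{gk} is immediate. Otherwise $k\ge1$, and we approximate $g_k$ in $L^{p_0}$ by Lipschitz fields vanishing on $\Delta(\xi,R/2)$. We make their flux zero by adding small multiples of a fixed Lipschitz field which vanishes on $\Delta(\xi,R/2)$ and has nonzero flux. The corresponding solutions lie in $H^1(\Om)^3$ and converge to $\cP_0g_k$ in $L^2(\Om)^3$. Applying \eqref{locab} to them, with radius $R'$, and passing to the limit, we get $|\cP_0g_k|\lesssim(\rho/R)^\alpha\m$ on $\Om(\xi,\rho)$. This proves \eqref{gk}, and the lemma follows by summing in $k$.
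\end{proof}

The next lemma is the main step. It is here that the loss in Lemma \ref{lem:decay} is balanced against the gain in Lemma \ref{lem:layer}.

\begin{lemma}\label{lem:key}
Let $\lambda\in\Sigma$, $r:=|\lambda|^{-1/2}\le R_0$, $r\le\rho\lesssim1$, and $K\ge1$. Let $E\subset\Om(\xi,\rho)$ be measurable. Suppose that either $\rho\le Kr$ or $\dist(E,\pO)\ge\rho/K$. Then
\[
\|\cP_\lambda g\|_{L^2(E)}\le C_K\,(r/\rho)^{1-\eta}\rho^{3/2}\m .
\]
\end{lemma}

\begin{proof}
In this proof the constants may depend on $K$. Let $f$ vanish outside $E$, with $\|f\|_2=1$. Let $v=\cR_\lambda f$, with traction $T$. By \eqref{energy}, $\|v\|_2\lesssim r^2$.

Let $R\ge\rho$, and suppose that $h\in L^2(\Om)^3$ vanishes in $\Om(\xi,R)$. By \eqref{energy} and Lemma \ref{lem:decay}, applied to $\cR_\lambda h$,
\[
\Big|\int v\cdot h\Big|=\Big|\int f\cdot\cR_\lambda h\Big|\le\|\cR_\lambda h\|_{L^2(\Om(\xi,\rho))}\lesssim(\rho/R)^{\frac12+\alpha}r^2\|h\|_2 .
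\]
Hence
\begin{equation}\label{vfar}
\|v\|_{L^2(\Om\setminus\Om(\xi,R))}\lesssim r^2(\rho/R)^{\frac12+\alpha},\qquad R\ge\rho .
\end{equation}

Let $S_0:=\Delta(\xi,8\rho)$. For $k\ge1$, let $R_k:=2^{k+2}\rho$ and $S_k:=\Delta(\xi,2R_k)\setminus\Delta(\xi,R_k)$. We claim that
\begin{equation}\label{Tk}
\|\Tt\|_{L^s(S_k)}\lesssim r^{1-\eta}\rho^{-1/2}\,2^{-k(1+\alpha)},\qquad k\ge0 .
\end{equation}
For $k\ge1$, cover $S_k$ by a bounded number of sets $\Delta(\zeta,R_k/8)$, with $\zeta\in S_k$. The set $\Om(\zeta,R_k/2)$ is disjoint from $\Om(\xi,R_k/2)$, so $f$ vanishes there. Also $R_k/8\ge r$. By \eqref{L3} and \eqref{vfar},
\[
\|\Tt\|_{L^s(S_k)}\lesssim r^{-1-\eta}R_k^{-1/2}\cdot r^2(\rho/R_k)^{\frac12+\alpha},
\]
which is \eqref{Tk}.

Now let $k=0$. If $\rho\le4Kr$, cover $S_0$ by a bounded number of surface balls of radius $r$, and apply \eqref{locc} with $F=f-\lambda v$. Since $\|F\|_2\lesssim1$ and $\|v\|_2\lesssim r^2$, this gives $\|\Tt\|_{L^s(S_0)}\lesssim r^{\frac12-\eta}$, as required. If $\rho>4Kr$, then $f=0$ wherever $\delta<\rho/K$. We cover $S_0$ by a bounded number of surface balls of radius $\rho/(4K)$, and apply \eqref{L3} together with $\|v\|_2\lesssim r^2$. This completes the proof of \eqref{Tk}.

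Finally, by \eqref{dual}, H\"older's inequality, \eqref{gball} and \eqref{Tk},
\[
\Big|\int_\Om\cP_\lambda g\cdot f\Big|\lesssim\sum_{k\ge0}r^{1-\eta}\rho^{-1/2}\,2^{-k(1+\alpha)}\,(2^k\rho)^{1+\eta}\m=(r/\rho)^{1-\eta}\rho^{3/2}\m\sum_{k\ge0}2^{-k(\alpha-\eta)} .
\]
The series converges by \eqref{eta}. Taking the supremum over $f$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Write $\delta=\delta(x)$ and $r=|\lambda|^{-1/2}$, so that $(|\lambda|\delta^2)^\beta=(\delta/r)^\alpha$. Since $B(x,\delta/2)\subset\Om(\xi,(a+1)\delta)$, Lemmas \ref{lem:int} and \ref{lem:stat} give $|\cP_0g(x)|\lesssim\m$. In view of this bound, \eqref{low} implies \eqref{high} when $\delta\lesssim r$, and \eqref{high} implies \eqref{low} when $\delta\ge r$. There are three cases.

\emph{Case 1: $r>R_0/a$.} Here $\delta\lesssim r$. By \eqref{diff}, \eqref{R0loc} with $R\approx1$, and \eqref{gball},
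\[
|\cP_\lambda g(x)-\cP_0g(x)|\lesssim\delta^\alpha r^{-2}\|\cP_\lambda g\|_2\lesssim(\delta/r)^\alpha\m .
\]

\emph{Case 2: $\delta\le r\le R_0/a$.} Here $x\in\Om(\xi,ar)$. By Lemmas \ref{lem:stat} and \ref{lem:key}, both $\cP_0g$ and $\cP_\lambda g$ have norm $\lesssim r^{3/2}\m$ in $L^2(\Om(\xi,\kappa ar))$. By \eqref{diff}, we may apply \eqref{locab} to their difference, with force $F=-\lambda\cP_\lambda g$ and radius $ar$. Then $\cE\lesssim\m$, and \eqref{low} follows.

\emph{Case 3: $r\le R_0/a$ and $r<\delta$.} Apply Lemma \ref{lem:key} with $E=B(x,\delta/2)$ and $\rho=(a+1)\delta$, and then Lemma \ref{lem:int}. We obtain $|\cP_\lambda g(x)|\lesssim(r/\delta)^{1-\eta}\m$. Since $1-\eta>1/2>\alpha$, this gives \eqref{high}.
\end{proof}

\begin{remark}\label{rem:compact}
Each $x\in\Om$ lies in $\Gamma(\xi)$ for all $\xi$ in a surface ball of radius $\delta(x)$. By the weak type $(1,1)$ inequality for the maximal function, one of these points satisfies $\m_g(\xi)\lesssim\delta(x)^{-2/p_0}\|g\|_{p_0}$. So, for $x$ in a compact subset of $\Om$, every bound in terms of $\m_g(\xi)$ gives a bound in terms of $\|g\|_{p_0}$.
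\end{remark}

\section{Proof of Theorem \ref{thm1}}

Let $p_0<p\le\infty$. We extend functions of $t$ by zero to $t\le0$, and denote the Laplace transform in $t$ by a hat.

\smallskip
\noindent{\bf Part 1: uniqueness.} Let $u$ be an $L^p$ solution with an admissible datum $g\in L^p(S)$, not necessarily tangential, and let $\lambda>0$. We have
\begin{equation}\label{Nhat}
N(\widehat u(\lambda))(\xi)\le\int_0^\infty e^{-\lambda t}N(u)(\xi,t)\,dt ,
\end{equation}
and the right side belongs to $L^p(\pO)$. By dominated convergence, $\widehat u(\lambda)$ is continuous in $\Om$ and converges non-tangentially a.e.\ to $\widehat g(\lambda)$. By \eqref{weak} and de Rham's theorem, it solves \eqref{res} with $f=0$. Lemma \ref{lem:P}(a) gives
\begin{equation}\label{laplace}
\widehat u(\lambda)=\cP_\lambda\widehat g(\lambda),\qquad\lambda>0 .
\end{equation}
Uniqueness follows from the injectivity of the Laplace transform.

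\smallskip
\noindent{\bf Part 2: the Poisson kernel in time.} Let $h\in L^{p_0}_{\tan}$. By \eqref{defP}, the map $\lambda\mapsto\cP_\lambda h$ is holomorphic from $\Sigma$ to $L^2(\Om)^3$. For fixed $x$, the value $\cP_\lambda h(x)$ is a pointwise limit of averages over small balls. These averages are holomorphic in $\lambda$, and they are uniformly bounded by Lemma \ref{lem:int}. So $\cP_\lambda h(x)$ is holomorphic in $\Sigma$.

Let $\gamma$ consist of the two rays $\arg z=\pm2\pi/3$, oriented upwards, and define
\[
\mathcal K(t)h(x):=\frac1{2\pi i}\int_\gamma e^{zt}\,\cP_zh(x)\,dz,\qquad t>0 .
\]
Since $\int_\gamma e^{zt}\,dz=0$, we may replace $\cP_zh$ by $\cP_zh-\cP_0h$ in this integral. On $\gamma$ we have $|e^{zt}|=e^{-|z|t/2}$. Using \eqref{high} for the first form of the integral and \eqref{low} for the second, we find, for $x\in\Gamma(\xi)$,
\begin{equation}\label{kernel}
|\mathcal K(t)h(x)|\lesssim k_{\delta(x)}(t)\,\m_h(\xi),\qquad k_\delta(t):=\frac1t\min\Big(\frac t{\delta^2},\frac{\delta^2}t\Big)^{\beta}.
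\end{equation}
The function $k_\delta$ is decreasing on $(0,\infty)$, and its integral is $2/\beta$, independently of $\delta$.

For $\lambda>0$, Fubini's theorem and Cauchy's formula give
\begin{equation}\label{LK}
\int_0^\infty e^{-\lambda t}\mathcal K(t)h(x)\,dt=\frac1{2\pi i}\int_\gamma\frac{\cP_zh(x)}{\lambda-z}\,dz=\cP_\lambda h(x).
\end{equation}
Both steps are justified because $\cP_zh(x)$ is bounded in $\Sigma$ and is $O(|z|^{-\beta})$ at infinity. Letting $\lambda\to0$, and using \eqref{low} and \eqref{kernel}, we also obtain
\begin{equation}\label{mass}
\int_0^\infty\mathcal K(t)h(x)\,dt=\cP_0h(x).
\end{equation}

\smallskip
\noindent{\bf Part 3: existence and the estimate.} For tangential $g\in L^p(S)$, define
\begin{equation}\label{defu}
u(x,t):=\int_0^\infty\mathcal K(\tau)\big[g(\cdot,t-\tau)\big](x)\,d\tau .
\end{equation}
Let $E\subset\Om$ be compact. By Remark \ref{rem:compact}, $\mathcal K(\tau)$ maps $L^{p_0}_{\tan}$ to $C(E)^3$, and its norm is bounded by an integrable function of $\tau$. Hence $u(\cdot,t)$ is well defined, continuous and divergence free in $\Om$ for a.e.\ $t$.

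Put $G(\xi,t):=\m_{g(\cdot,t)}(\xi)$, and let $\mathcal M_t$ be the Hardy--Littlewood maximal operator in the variable $t$. By \eqref{kernel} and the properties of $k_\delta$,
\begin{equation}\label{pointwise}
N(u)(\xi,t)\lesssim\sup_{\delta>0}\int_0^\infty k_\delta(\tau)\,G(\xi,t-\tau)\,d\tau\lesssim\mathcal M_tG(\xi,t).
\end{equation}
Since $p>p_0>1$, the maximal theorem, applied first in $t$ and then in $\xi$, gives \eqref{mainLp}. The case $p=\infty$ gives \eqref{mainMax}.

By \eqref{LK}, we have $\widehat u(\lambda)=\cP_\lambda\widehat g(\lambda)$ for $\lambda>0$. Therefore $\lambda\int\widehat u\cdot\psi=\int\widehat u\cdot\Delta\psi$ for every divergence free $\psi\in C_0^\infty(\Om)^3$. The two sides of \eqref{weak} thus have the same Laplace transform, and \eqref{weak} holds.

\smallskip
\noindent{\bf Part 4: the boundary values.} Suppose first that $g(\xi,t)=\sum_{j=1}^J1_{I_j}(t)h_j(\xi)$, where the $I_j$ are bounded intervals and $h_j\in L^p_{\tan}$. If $t>0$ is not an endpoint of any $I_j$, there is $\tau_0>0$ such that $g(\cdot,t-\tau)=g(\cdot,t)$ for $0<\tau<\tau_0$. By \eqref{mass} and \eqref{kernel}, for $x\in\Gamma(\xi)$,
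\[
\big|u(x,t)-\cP_0[g(\cdot,t)](x)\big|\lesssim\sum_j\m_{h_j}(\xi)\int_{\tau_0}^\infty k_{\delta(x)}(\tau)\,d\tau .
\]
For a.e.\ $\xi$, the right side tends to $0$ as $x\to\xi$. By Theorem \ref{thmA}(a), $u\to g$ non-tangentially a.e.\ on $S$.

For $p<\infty$, such step functions are dense among the tangential fields in $L^p(S)$. The maximal estimate \eqref{mainLp} then extends the a.e.\ convergence to all tangential $g\in L^p(S)$. For $p=\infty$, note that $u(\cdot,t)$ depends only on the values of $g$ before time $t$. We may therefore truncate $g$ in time and use the case $p<\infty$. This completes the proof of Theorem \ref{thm1}. \qed

\section{Proof of Theorem \ref{thm2}}

Uniqueness was proved in Part 1 of the preceding section.

\smallskip
\noindent{\bf (ii) implies (i).} Let $g\in L^p(S)$ be admissible. For a.e.\ $t$, let $\phi(\cdot,t)$ be the solution of the Neumann problem with datum $g(\cdot,t)\cdot n$. Then $\|N(\nabla\phi)\|_{L^p(S)}\lesssim\|g\|_{L^p(S)}$. The harmonic field $\nabla\phi(\cdot,t)$ has non-tangential limits a.e., so $g_1:=g-\nabla\phi|_S$ is tangential, and $\|g_1\|_{L^p(S)}\lesssim\|g\|_{L^p(S)}$. Let $u_1$ be the solution with datum $g_1$ given by Theorem \ref{thm1}. The field $\nabla\phi$ is divergence free, and both sides of \eqref{weak} vanish for it. Hence $u:=u_1+\nabla\phi$ is an $L^p$ solution with datum $g$, and it satisfies \eqref{mainLp}.

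\smallskip
\noindent{\bf (i) implies (ii).} Let $h\in L^p(\pO)$ have mean zero. By \cite{DK1}, $(N)_{p_0}$ holds in $\Om$. So there is a harmonic function $\phi$ with Neumann datum $h$ and $N(\nabla\phi)\in L^{p_0}(\pO)$. We must estimate $N(\nabla\phi)$ in $L^p$.

For $\lambda>0$, apply (i) to the datum $g(\xi,t):=e^{-\lambda t}h(\xi)n(\xi)$. By \eqref{laplace}, its solution satisfies $\widehat u(\lambda)=(2\lambda)^{-1}\cP_\lambda(hn)$. By \eqref{Nhat}, H\"older's inequality in $t$, and \eqref{mainLp},
\begin{equation}\label{unif}
\|N(\cP_\lambda(hn))\|_p\lesssim\lambda\cdot\lambda^{-1/p'}\|g\|_{L^p(S)}\lesssim\|h\|_p ,
\end{equation}
uniformly in $\lambda$. On the other hand, $\nabla\phi$ solves \eqref{res} with $f=0$ and pressure $-\lambda\phi$. So Lemma \ref{lem:P}(a) gives
\[
\cP_\lambda(hn)=\nabla\phi+\cP_\lambda\big(hn-\nabla\phi|_{\pO}\big).
\]
The field $hn-\nabla\phi|_{\pO}$ belongs to $L^{p_0}_{\tan}$. By \eqref{high} and Remark \ref{rem:compact}, the last term tends to $0$ at each point of $\Om$ as $\lambda\to\infty$. Thus
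\[
N(\nabla\phi)\le\liminf_{j\to\infty}N(\cP_j(hn)).
\]
Fatou's lemma and \eqref{unif} give $\|N(\nabla\phi)\|_p\lesssim\|h\|_p$, which is $(N)_p$. \qed

\begin{remark}\label{rem:infty}
The last argument also applies when $p=\infty$. If \eqref{mainMax} held for all bounded admissible data, then every bounded Neumann datum of mean zero would give a harmonic function with bounded gradient. This is false in a ball. So the restriction to tangential data in Theorem \ref{thm1} is not caused by the roughness of the boundary.
\end{remark}

\end{document}
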